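# The Atiyah–Jones conjecture for compact complex surfaces

Claude

*Autonomous unpublished manuscript*

## 0. Introduction.

In [AJ], Atiyah and Jones compared the moduli space of $SU(2)$ instantons of charge $k$ on $S^4$ with the space of all connections modulo gauge. They conjectured that the two have the same homotopy groups in a range which grows with $k$. Taubes [T3] showed on every closed Riemannian 4-manifold that any given discrepancy disappears once enough instantons have been added, the number depending on the discrepancy. The conjecture itself was proved by Boyer, Hurtubise, Mann and Milgram [BHMM]. It was extended to ruled surfaces by Hurtubise and Milgram [HM], and to rational surfaces by Gasparim [Gas].

Less is known about other manifolds, and the question is raised in [C] and [D3]. On a projective surface the moduli spaces of large charge are irreducible [GL], [O], and Li [Li] computed their first two Betti numbers. These arguments restrict bundles to curves, and a non-algebraic surface may contain no curves at all.

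The main result of this paper (Theorem 1.1) is that the conjecture holds for $SU(2)$ on every compact complex surface with any Hermitian metric, Kähler or not. The proof is analytic and does not use the classification of surfaces. It gives no explicit range.

The main tool is that the Coulomb self-energy of the curvature density is superharmonic along quaternionic lines of zero modes. Concentrated curvature can therefore be spread out, in families, without leaving the holomorphic structures. Averaging a second variation in this way goes back to Bourguignon–Lawson [BL] and Taubes [T1]. The metric is flattened by a parametrised form of a device of Buchdahl [B2, §2]. The last step adapts the method of [T3] and [D2] for cancelling self-dual curvature.

## 1. Preliminaries.

Let $X$ be a compact connected complex surface with a Hermitian form $\omega$. Anti-self-duality is conformally invariant, so by [Gau] it can be assumed that $\partial\bar\partial\omega=0$. Let $E$ be the $SU(2)$ bundle with $c_2=k$ and $\mathcal A_k$ its space of smooth connections. Let $\mathcal B_k^*$ be the space of irreducible connections modulo gauge, and $M_k\subset\mathcal B^*_k$ the anti-self-dual (ASD) ones. By [B1], $M_k$ is the moduli space of stable 2-bundles with trivial determinant.

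**Theorem 1.1.** *For every $Q\ge0$ there is $k_0=k_0(X,\omega,Q)$ such that for $k\ge k_0$ the inclusion $M_k\subset\mathcal B_k^*$ induces isomorphisms on $\pi_q$ and on $H_q(\,\cdot\,,\mathbb Z)$ for all $q\le Q$.*

**Corollary 1.2.** *For large $k$ the complex space $M_k$ is irreducible. In any fixed range of degrees its rational cohomology is, for large $k$, freely generated by copies of $H_i(X,\mathbb Q)$ in degree $4-i$, $0\le i\le3$.*

The space $\mathcal S_k$ of stable integrable connections retracts onto the irreducible ASD connections, and these form the homotopy fibre of $M_k\to\mathcal B_k^*$. So it must be shown that $\mathcal S_k$ is $Q$-connected.

From now on $Q$ is fixed, $q\le Q$, and $k$ is large. Metrics will range over a fixed compact family. The constants $C,c>0$ do not depend on $k$ or on the connection unless this is stated.

Scale the norm on $\mathfrak{su}(2)$ so that $\rho=|F^-|^2-|F^+|^2$ has integral $k$. Put $n(U)=\int_U|F|^2$ and $n(x,R)=n(B(x,R))$. Write $\|\cdot\|$ for the $L^2$ norm and $\|\cdot\|_p$ for the $L^p$ norm. Put $\|a\|_A=\|a\|+\|\nabla_Aa\|$, with dual norm $\|\cdot\|_{-A}$, and
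$$\|f\|_\sharp=\sup_x\int|f|\,d(x,\cdot)^{-2}\le C\|f\|_4 .$$

By Kato's inequality the following facts hold uniformly in $A$. First,
$$\|a\|_4+\|a/d(x,\cdot)\|\le C\|a\|_A,\qquad \int|f||a|^2\le C\|f\|_\sharp\|a\|_A^2 .\tag{1.3}$$
Second, the heat kernel of $\nabla^*\nabla$ is dominated by the scalar one. Hence $\nabla^*\nabla+1-f$ has at most $C\int f^2$ non-positive eigenvalues; this is the Cwikel–Lieb–Rozenblum (CLR) inequality [RS].

Third, suppose that $\|F^+\|_\sharp\le c$ and $|\nabla^*\nabla\xi|\le|f|+C|\nabla\xi|+C(1+|F^+|)|\xi|$. Then
$$\|\xi\|_\infty\le C(\|f\|_\sharp+\|\xi\|),\qquad\|\nabla\xi\|_A\le C\|f\|+C(1+\|F\|)\|\xi\|_\infty .\tag{1.4}$$
The first bound follows by applying Green's formula to $|\xi|^2$. The second follows from the Bochner formula and $\|\nabla\xi\|_4^2\le C\|\xi\|_\infty\|\nabla^2\xi\|$.

Call an open set *Euclidean* if the metric is standard there in holomorphic coordinates. On such a set the quaternions $I_0=1,I_1,I_2,I_3$ act on 1-forms, $I_1$ being the complex structure. They commute with the Dirac operator $D=d_A^*\oplus\sqrt2\,d_A^+$. The operators $D^*D$ and $DD^*$ differ from $\nabla^*\nabla$ by the actions of $F^-$ and $F^+$ respectively, and
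$$\textstyle\sum_j(I_ja\wedge I_ja)^+=0.\tag{1.5}$$

Define the 1-Lipschitz function $r$ by $n(x,r(x))=3/4$. If $\|F^+\|$ is small then $n(x,cr(x))$ is as small as desired, for otherwise rescaling would produce a non-flat instanton on $\mathbb R^4$ of charge at most $3/4$. So the balls $B(x,cr(x))$ carry Uhlenbeck gauges [U]. The Sobolev inequality on these balls gives, for $a$ supported in a Euclidean set,
$$\|a\|_A\le C(\|a/r\|+\|Da\|).\tag{1.6}$$

Put $\mathcal V=\mathrm{End}_0E$, and let $P=2\bar\partial_A^*\bar\partial_A+i\Lambda F_A$ act on $\mathcal V\oplus(\mathcal V\otimes K_X)$. The curvature of $A$ cancels from this expression. Thus $P$ is a covariant Laplacian, twisted by a fixed 1-form, plus a fixed potential. It equals $\nabla^*\nabla$ on Euclidean sets.

The operator $P$ has at most $C$ eigenvalues below 1. By Kato's and Caccioppoli's inequalities, the corresponding unit eigensections satisfy
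$$|\psi|\le C,\qquad\|\,|\nabla\psi|\,\xi\|\le C\|\xi\|_A\quad\text{for all }\xi.\tag{1.7}$$
Let $\mu(A)$ be the smaller of 1 and the lowest eigenvalue. By (1.7) it is Lipschitz for the $L^2$ distance. An ASD connection has $\mu>0$ exactly when it is irreducible and *unobstructed*, meaning that $H^2(\mathcal V)=0$.

**Lemma 1.8.** *For a suitable $C_0$, the set $\{\mu>0,\ C_0\|F^+\|_\sharp<\mu^2\}$ retracts onto its ASD elements. The retraction is a flow along which $F^+(t)=e^{-t}F^+(0)$ and $\|\dot A\|\le C\|F^+\|_\sharp/\mu$.*

**Proof:** Write a self-dual form as $\xi=u\omega+v+\bar v$. Pairing $d_A^*\xi$ with $I_1d_Au$ and using $\partial\bar\partial\omega=0$ gives
$$\|d_Au\|^2\le C\|d_A^*\xi\|\|d_Au\|+C\|F^+\|_\sharp\|u\|_A\|\xi\|_A .$$
Also $\|\bar\partial^*v\|\le C(\|d_A^*\xi\|+\|u\|_A)$. The definition of $\mu$ now yields $\|\xi\|_A\le C\mu^{-1}\|d^*_A\xi\|$.

Define the flow by $\dot A=-d_A^*\xi$, where $d_A^+d_A^*\xi=F^+$. It has the stated properties, and $\mu^2-C_0\|F^+\|_\sharp$ does not decrease if $C_0$ is large. By (1.4), $\int\|\dot A\|_A\,dt$ is finite, so the curvature cannot concentrate. The connections therefore stay bounded in $L^4_1$ modulo gauge, and elliptic estimates give existence for all time and smooth convergence. ∎

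The same flow works on the round $S^4$ whenever $\|F^+\|_\sharp$ is small, by the Weitzenböck formula.

The rest of the paper is arranged as follows. Obstructed and unstable bundles are discarded in §2, and in §3 the metric is made Euclidean near much of the curvature. In §§4–6 any sphere of instantons is deformed to one on which $\mu$ is bounded below independently of $k$. After this, small errors in the equation do no harm. That freedom is used in §7 to split off instantons one at a time. In §8 the instantons so obtained are used to contract the sphere.

## 2. Unstable and obstructed bundles.

If $L$ is a line bundle whose degree is bounded above, then $h^0(L)\le C$. If $E$ is stable then also $h^0(\mathcal V\otimes L)\le C$. Indeed, in Hermitian–Einstein metrics a holomorphic section has $\|\nabla\psi\|\le C\|\psi\|$, and CLR applies. In particular $M_k$ is locally defined by at most $C$ equations in a manifold of dimension $4k+O(1)$.

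**Lemma 2.1.** *Fix $d$. In the Kuranishi space of any bundle, the bundles with a saturated line subsheaf $L$ such that $|\deg L|\le d$ lie in countably many submanifolds of codimension at least $k-C_d$.*

**Proof:** By semicontinuity these bundles are covered by countably many submanifolds along which $L$ and the inclusion $s$ vary holomorphically. Composition with $s$ gives a map $H^1(\mathcal V)\to H^1(E\otimes L^{-1})$. It sends the tangent space of such a submanifold into $s\cdot H^1(\mathcal O)$.

The sheaf map $\mathcal V\to E\otimes L^{-1}$ has kernel $L^2$ and cokernel of finite length. So the map on $H^1$ has corank at most $h^2(L^2)\le C_d$. Finally,
$$h^1(E\otimes L^{-1})\ge k-L\cdot(L+K_X)-2\chi(\mathcal O)\ge k-C_d$$
by the Hodge index inequality. ∎

**Lemma 2.2.** *For each $m$, the obstructed locus in $M_k$ has dimension less than $4k-m$ when $k$ is large.*

**Proof:** The argument is modelled on [D1]. Suppose a manifold $T$ of dimension at least $4k-m$ carries a holomorphic family $0\ne\phi\in H^0(\mathcal V\otimes K_X)$. Constants may now depend on $m$. At the cost of $h^0(K_X^2)$ dimensions, $\delta=\mathrm{tr}\,\phi^2$ is constant on $T$.

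If $\delta=0$ then $L=\ker\phi$ satisfies $-\deg K_X\le2\deg L<0$, which contradicts Lemma 2.1.

Otherwise let $\Sigma$ be the divisor of $\delta$, and $\Sigma'$ a component of it. Suppose that for general points of $T$ the pull-back of $E$ to the normalisation of $\Sigma'$ has a maximal line subbundle $N$ of degree $e>0$. The tangent space of $T$ is killed by the map $H^1(\mathcal V)\to H^1(N^{-2})$. This map has corank at most $h^2(\mathcal V(-\Sigma'))\le C$, and $h^1(N^{-2})\ge2e-1$. Hence $e\le C$.

The components of members of $|2K_X|$ lie in finitely many homology classes. Filtering $\mathcal O_\Sigma$ therefore gives $h^0(\Sigma,\mathcal V\otimes K_X^2)\le C$. So multiplication by $\delta$ on $H^1(\mathcal V)$ has kernel of dimension at most $C$. But a tangent vector $a$ to $T$ has $[\phi,a]=0$ in cohomology, and
$$[\phi,[\phi,a]]=2\delta a-2\,\mathrm{tr}(\phi a)\,\phi .$$
Thus $\dim T\le C+h^1(K_X)$, a contradiction. ∎

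Let $\mathcal S_k^u\subset\mathcal S_k$ be the unobstructed part. The following result is in [HL]: if a space is locally defined by $w$ equations in $\mathbb C^N$, then the inclusion of the complement of a closed analytic subset of dimension $d$ is $(N-w-d-1)$-connected. With Lemma 2.2, this reduces Theorem 1.1 to showing that *$\mathcal S^u_k$ is $Q$-connected*.

Corollary 1.2 then follows too. The unobstructed locus is smooth and dense, and the rational cohomology of $\mathcal B_k^*$ is as stated [DK, Ch. 5].

## 3. Flattening the metric.

**Lemma 3.1.** *There are $R_0>0$ and a family of $\partial\bar\partial$-closed metrics $\omega_t$, parametrised by a simplex and defining the same degrees as $\omega$, with the following property. For any map $S^q\to\mathcal S_k$ one can choose $t(s)$ and $\zeta_s:X\to[0,1]$, continuous in $s\in S^q$ and with $\zeta_s$ in a fixed compact subset of $C^\infty(X)$, such that*

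(a) *$B(x,R_0)$ is Euclidean for $\omega_{t(s)}$ whenever $\zeta_s(x)>0$;*

(b) *the $\omega_{t(s)}$-ASD connection on the bundle at $s$ has $\int\zeta_s^4\rho\ge k/2$.*

**Proof:** As in [B2, §2], near each point $y$ there is a real 1-form $\gamma^y$, vanishing to second order at $y$, such that $\omega+(d\gamma^y)^{1,1}$ is Euclidean. Partitions of unity in $y$ make first the coordinates (with values in $T_yX$), and then $\gamma^y$, depend smoothly on $y$.

Embed $X$ in $\mathbb R^N$, put $m=8N(Q+1)$, and let $\ell$ be small. For $0\le i<m$ let $J_i=\ell\,(\mathbb Z+(i/m,(i+1)/m))$. Let $W_i\subset X$ be the set of points with some coordinate in $J_i$. Each point lies in at most $N$ of these sets.

Choose smooth functions $\alpha_i$ on $\mathbb R$ with $|\alpha_i(y)-y|\le\ell$ and $|\alpha_i'|\le C$, locally constant outside the middle thirds of the intervals of $J_i$. For $t$ in the standard simplex, apply $\sum t_i\alpha_i$ to each coordinate of $x$ and project back to $X$. Call the result $\pi_t(x)$. Put
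$$\gamma_t(x)=\gamma^{\pi_t(x)}(x),\qquad\omega_t=\omega+(d\gamma_t)^{1,1}.$$
Then $|\gamma_t|\le C\ell^2$ and $|d\gamma_t|\le C\ell$, with $C$ independent of $\ell$. The metric $\omega_t$ is Euclidean wherever $\pi_t$ is locally constant.

Represent the given map by $\omega$-ASD connections. The open sets $O_i=\{s:n(W_i)<2Nk/m\}$ cover $S^q$. Shrink them so that each point lies in at most $q+1$. Take a subordinate partition of unity $t_i(s)$, and cutoffs $e_i(s)$ supported in $O_i$ and equal to 1 on $\mathrm{supp}\,t_i$.

Let $\eta_i$ be a cutoff supported in $W_i$, equal to 1 where some coordinate is in the middle half of an interval of $J_i$, with $|d\eta_i|\le C/\ell$. Then $\zeta=\prod(1-e_i\eta_i)$ satisfies (a), and $\int\zeta^4\rho\ge3k/4$.

Now move linearly from $\omega$ to $\omega_t$. The ASD connection has velocity $\dot A=I_1d_Au$ for some $u$, and $\omega'\wedge d_A\dot A=-d\gamma_t\wedge F$ for the current metric $\omega'$. Pairing with $u$ and integrating by parts gives $\|\dot A\|\le C\ell^2\sqrt k$. So $\int\zeta^4\rho$ changes at a rate of at most $C\sup|d\zeta|\,\|F\|\|\dot A\|\le C\ell k$. Fixing $\ell$ small gives (b). ∎

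Let $\mathcal R_k$ be the space of pairs $(t,A)$ such that $\mu>0$ and $C_0\|F^+\|_\sharp<\mu^2$ for the metric $\omega_t$. By Lemma 1.8 it is homotopy equivalent to $\mathcal S_k^u$.

## 4. Localised zero modes.

Let $\Omega'\subset\Omega$ be the Euclidean balls $\{|x|<R\}\subset\{|x|<2R\}$, or the annuli $\{R'<|x|<R\}\subset\{R'/2<|x|<2R\}$. All dimensions from now on are real. A linear condition is always imposed on all four forms $I_ja$, so that the spaces remain quaternionic.

**Lemma 4.1.** *Fix $N$. Suppose that $\|F^+\|_{L^2(\Omega)}\le c$, and let $n\ge n(\Omega)$ be large. There are concentric domains $\Omega'\subset U\subset U^+\subset\Omega$, the boundaries of $U$ and $U^+$ being at relative distance at least $n^{-1/8}$, and a quaternionic space $V$ of adjoint-valued 1-forms supported in $U$, such that*
$$\dim V\ge8\,n(U^+)-C_Nn^{7/8}.$$
*Each $a\in V$ satisfies $Da=0$ on $\Omega'$ and*
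$$\|\,|x|\,Da\|_4\le n^{-N}\|a/|x|\,\|_{L^2(\Omega\setminus\Omega')}.$$

**Proof:** Each boundary component is treated separately at its own scale, so consider the outer one with $R=1$. Put $\delta=n^{-1/8}$. Choose a shell of width $10\delta$ in $1<|x|<2$ whose energy is $O(n^{7/8})$. Its outer sphere bounds $U^+$ and its middle sphere bounds $U$.

The first step is to make the connection trivial beyond the shell, at a cost $O(n^{7/8})$ in energy. It uses an averaging argument of the type in [HKL].

Let $\varrho\le\delta$ be a smooth function comparable to $\min(r,\delta)$, with $|d\varrho|\le1/2$. Cover the shell, with bounded overlap, by balls of radii $\varrho_\alpha\approx c\varrho$ whose doubles carry Uhlenbeck gauges. At most $C\min(n,16^j)$ of them have radius about $2^{-j}$, so $\sum\varrho_\alpha\le Cn^{3/4}$.

Regard $E$ as a quaternionic line bundle. Each gauge gives a unit section $s_\alpha$ with $\|\nabla(\chi_\alpha s_\alpha)\|_4\le C$, where $\chi_\alpha$ is a cutoff equal to 1 on the ball. Put $s=\sum\chi_\alpha s_\alpha v_\alpha$, with the $v_\alpha$ independent and uniform in the unit ball of $\mathbb H$.

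Let $R_1$ range over an interval of length $\delta$ in the outer half of the shell, and put $y=(R_1-|x|)/\varrho$. On the layer $0\le y\le1$ consider the section $\Sigma=(g(y)s,\,y)$ of $E\oplus\mathbb H$, where $g=1$ on $[0,1/2]$ and $g=0$ near 1. Almost surely it has no zeros. Its quaternionic orthogonal complement, with the projected connection, is $(E,A)$ at $y=1$ and is trivial at $y=0$. The curvature of this complement is at most $C(|F|+|\nabla\Sigma|^2/|\Sigma|^2)$.

The expectation of $|\Sigma|^{-4}$ is at most $C(1+|\log y|)$. So the mean of $\int|\nabla\Sigma|^4|\Sigma|^{-4}$ over $R_1$ and the $v_\alpha$ is at most $C\delta^{-1}\sum\varrho_\alpha\le Cn^{7/8}$.

A suitable choice, after smoothing, gives a connection on a flat 4-torus. It equals $A$ on $U$ and has energy $O(n^{7/8})$ in and beyond the shell. By the index theorem the quaternionic space $\ker D$ has dimension at least $8n(U^+)-O(n^{7/8})$.

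It remains to cut off. By CLR there are $O(n^{7/8})$ linear conditions under which a form $b$ supported in and beyond the shell satisfies
$$n^{1/5}\|b\|+\|b\|_4\le C\|Db\|.$$
Take cutoffs $\chi_0,\dots,\chi_J$ which rise from 0 to 1 across successive layers of the inner half of the shell. Impose these conditions on each $\chi_ia$, for $a\in\ker D$. Then
$$n^{1/5}\|\chi_ia\|+\|\chi_ia\|_4\le C_Jn^{1/8}\|a\|_{L^2(\mathrm{supp}\,d\chi_i)},$$
and for $i\ge1$ the last norm is at most $\|\chi_{i-1}a\|$. Each layer gains a factor $n^{-3/40}$. So for large $J$ the map $a\mapsto(1-\chi_J)a$ is injective on this subspace, and its image is the required $V$. ∎

## 5. The self-energy of the curvature.

For a function $\mathcal E$ on $\mathcal A_k$ let $\mathcal E''(a)$ be the coefficient of $t^2$ in $\mathcal E(A+ta)$. For $a$ supported in a Euclidean ball put
$$\Box\mathcal E(a)=\textstyle\sum_j\mathcal E''(I_ja).$$

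The first two coefficients in the expansion of $\rho\,dV$ are $-2d\langle a\wedge F\rangle$ and $-d\langle a\wedge d_Aa\rangle$. The 3-form $\sum_j\langle I_ja\wedge d_AI_ja\rangle$ is bilinear in $a$ and $\nabla a$, natural under rotations, and invariant under the unit quaternions. Since $T^*\otimes S^-$ has two irreducible summands, it is a multiple of $*d|a|^2$ plus $O(|a||Da|)$. Translating an instanton determines the multiple, and gives
$$\Box\int w\rho=\int\Delta w\,|a|^2+O\Big(\int|dw||a||Da|\Big),\qquad\Delta=\textstyle\sum\partial_i^2.\tag{5.1}$$

Put $\nu=|F^-|^2$, and decompose $a=\iota_vF^-+a^\perp$ orthogonally at each point. The decomposition commutes with the $I_j$, and $|a|^2=|a^\perp|^2+\frac12\nu|v|^2$. Up to a term containing $F^+$, the first variation of $\rho$ is $\mathrm{div}(\nu v)$.

Let $N(x,y)$ be a symmetric kernel of short range. Up to terms containing $Da$ or $F^+$, it follows that
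$$\Box\,\tfrac12\!\iint\! N\rho\rho=\iint\Big[\Delta_xN\,|a^\perp(x)|^2+\tfrac14\nu(x)\sum_j\nabla^2N\big(I_jv(x),I_jv(y)\big)\Big]\nu(y).\tag{5.2}$$
Here $\nabla^2N(v,v')$ is the second derivative along the vector $(v,v')$ on $X\times X$. If $N=\phi(x-y)$, the sum over $j$ equals $\Delta\phi\,|v(x)-v(y)|^2$. So (5.2) is non-positive whenever $\phi$ is superharmonic.

Two kernels will be used. Let $d=d(x,y)$, and let $\vartheta(d)$ be a cutoff equal to 1 for $d\le R_0/4$ and to 0 for $d\ge R_0/2$. Put $\sigma=k^{-0.49}$ and let $\lambda_0>0$ be small. Define $\Psi$ and $\Psi'$ to be $\frac12\iint N\rho\rho$ for the respective kernels
$$N=\zeta(x)^4\zeta(y)^4\,\vartheta\,\big[(d^2+\sigma^2)^{-1}+(d^2+\sigma^2)^{-0.99}\big],\qquad N=-\vartheta\log(d^2+\lambda_0^2).$$
The first will spread the curvature out. The second serves only to prevent bubbling.

Call $B=B(x_0,R)$ a *test ball* if
$$\sigma\le R\le R_0/100,\qquad\zeta\ge\tfrac12\zeta(x_0)>0\ \text{ on }5B,\qquad n(B)\ge k^{1/200},\qquad n(2B)\le Cn(B).$$

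**Proposition 5.3.** *Suppose that $\|F^+\|_4\le Ck^{-5}$ and $r\ge\lambda_0$. For each test ball there is a quaternionic space $V$ of forms supported in $2B$, with $\dim V\ge2n(B)$, on which $\|Da\|_4\le k^{-100}\|a\|$ and*
$$\Box\Psi(a)\le-c\,\zeta(x_0)^8\!\int\!\big(n(B)R^{-3}+(r+\sigma)^{-3.98}\big)|a|^2+C\!\int\! e\,|a|^2,\tag{5.4}$$
$$\Box\Psi'(a)\le-c\|a\|_A^2+Ck\|a\|^2.\tag{5.5}$$
*Here $e(x)=k+\int(\zeta(x)+d)^6(d+\sigma)^{-2.02}|F(y)|^2dy$, and the constants do not depend on $\lambda_0$.*

**Proof:** Start with the space of Lemma 4.1. By Vitali's lemma there are disjoint balls $B_i=B(x_i,r(x_i))$ centred in $U$ such that every ball $B(x,5r(x))$ with $x\in U$ contains one of them. There are at most $\frac43n(U^+)+O(n(B)^{1/2})$ of these.

Impose $\int\nu v=0$ on each $B_i$ and on $B$. This is four real conditions for each ball, and they are quaternionic. Since $8-\frac{16}3>2$, the dimension is as claimed. For each of these balls $B'$,
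$$\int_{B'}|v(x)-v(y)|^2\nu(y)\,dy\ge|v(x)|^2\int_{B'}\nu .$$
So for any decreasing function $G\ge0$,
$$\iint G(d)\big[|a^\perp(x)|^2+\tfrac14\nu(x)|v(x)-v(y)|^2\big]\nu(y)\ge c\int\big(G(5r)+n(B)G(3R)\big)|a|^2.\tag{5.6}$$
Only points $x,y\in5B$ are needed on the left.

Write the kernel of $\Psi$ as $\Xi\phi$, with $\Xi=\zeta(x)^4\zeta(y)^4$. Then
$$-\Delta\phi\ge c(d+\sigma)^{-3.98}-C,\qquad|\nabla\phi|\le C(d+\sigma)^{-3},\qquad|\nabla\Xi|^2/\Xi+|\nabla^2\Xi|\le C(\zeta(x)+d)^6 .$$
The derivative of $\phi$ along $(v,v')$ depends only on $v-v'$. So Young's inequality absorbs the mixed terms of (5.2) into half of the main term, leaving $C\int e|a|^2$. The kernel has $C^2$ norm at most $Ck^2$, so the terms omitted from (5.2) are $O(\|a\|^2)$. Now (5.6) gives (5.4).

The kernel of $\Psi'$ satisfies $-\Delta\phi\ge c(d+\lambda_0)^{-2}-C$, and $|\nabla^j\phi|\le Cd^{-j}$ for $j=1,2$. By (1.3) the omitted terms are at most $Ck(\|Da\|\|a\|_A+\|F^+\|\|a\|_A^2)$. Then (5.6) and (1.6) give (5.5). ∎

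## 6. Deformation to regular connections.

**Proposition 6.1.** *There is $\tau>0$ such that for large $k$ every map $S^q\to\mathcal R_k$ is homotopic to one with the following properties. Each value is ASD and has $\mu\ge\tau/4$. Each value has a ball $B$ of fixed radius such that $10B$ is Euclidean, $n(B)\ge ck$, and $n(x,R)\le CkR$ for $x\in2B$ and $R\ge\sigma$.*

The proof occupies this section. Represent the map by unobstructed ASD connections $A_s$ as in Lemma 3.1. The metric and $\zeta$ depend on $s$, and are kept fixed from now on.

*Constraints.* Let $T=\bar\partial_A$ act on $\mathcal V\otimes K_X$, and put $\beta=\mathrm{tr}\,b(T^*T)$. Here $b(x)=\int_x^\infty\chi(y)\,dy/y$, and $\chi$ is a cutoff equal to 1 on $[0,1]$ and to 0 on $[2,\infty)$. So $\beta\ge0$, and $\beta$ tends to infinity at obstructed bundles.

Let $g\ge0$ be smooth, zero on $[1/2,\infty)$ and greater than 100 on $(-\infty,1/4]$. Put
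$$h=g\Big(k^{-1}\!\int\zeta^4\rho\Big)+k^{20}\|F^+\|_4^4+\epsilon(\Psi'+1)+\epsilon'\beta .$$
Call an integrable connection *admissible* if each of the four terms is at most 100. They are then all non-negative.

The constants are chosen in the following order. First take $\epsilon\le k^{-10}$ so small that the third term is at most $1/2$ on the given family, for every $\lambda_0$. Then take $\lambda_0$ so small that admissibility forces $r\ge\lambda_0$. Finally take $\epsilon'\le k^{-10}\lambda_0^2$ so small that $h\le1$ on the family. The admissible connections are bounded in $L^4_1$ modulo gauge, and are uniformly unobstructed.

Let $f_0$ be smooth and convex, positive exactly on $(-\infty,1)$, zero on $[1,\infty)$, with $f_0(1/2)=1$. Put $f(x)=f_0(x/\tau)$ and $Z=\mathrm{tr}\,f(P)$. On admissible connections $Z\le N_0$ for large $k$, with $N_0$ independent of $\tau$. By (1.7) the first two derivatives of $Z$ are bounded by $C_\tau$ with respect to the $L^2$ norm.

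*Charts.* Let $A$ be admissible and let $a\in\ker\bar\partial_A$ be small. The implicit function theorem gives an integrable connection $A'=A+a+\bar\partial_A^*\xi$, where $\xi$ is holomorphic in $a$ and vanishes to second order. It then gives a small Hermitian trace-free $u$ with
$$i\Lambda F(e^u\cdot A')+u=i\Lambda F(A).$$
The sign of the action is chosen so that the linearisation $\mathcal L$ in $u$ has quadratic form $\|\nabla u\|^2+\|u\|^2$. Put $\mathrm{ex}_A(a)=e^u\cdot A'$.

On an $L^4_1$ ball of fixed radius, $h$, $\Psi$ and $Z$ have bounded third derivatives in these charts. The radius and the bounds depend on $k,\epsilon,\epsilon',\lambda_0$ and $\tau$, but not on $A$.

Let $V$ be as in Proposition 5.3. The complex-linear operator $\mathcal D=\bar\partial\oplus\Lambda\partial$ on $(0,1)$-forms is equivalent to $D$ on Euclidean sets. Impose the $O(1)$ conditions that $\mathcal Da$ be orthogonal to the eigenspaces of $\mathcal D\mathcal D^*$ below 1. By (1.4), the projection $\tilde a$ of $a$ to $\ker\mathcal D$ then satisfies $\|\tilde a-a\|_A\le k^{-90}\|a\|$.

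Require also that the derivatives of $\int\zeta^4\rho$ and $\Psi$ vanish on $\tilde a$. Put
$$\tilde\Box\mathcal E(a)=\textstyle\sum_j(\mathcal E\circ\mathrm{ex}_A)''(\widetilde{I_ja}).$$

**Lemma 6.2.** *On this space $\tilde\Box h\le Ck^{-1}\|a\|^2$. For $\Psi$ and for $Z$, the forms $\tilde\Box$ and $\Box$ differ by $O(k^{-50}\|a\|^2)$.*

**Proof:** The quadratic term of $\xi$ may be very large. However, it changes sign under $I_1$, and so it cancels from the sum exactly.

Since $\mathcal D\tilde a=0$, the section $u$ has no linear term. The sum $u_2$ of its four quadratic terms satisfies, by (1.5),
$$|\mathcal Lu_2|\le C\textstyle\sum_j(|a||b_j|+|b_j|^2),\qquad b_j=\widetilde{I_ja}-I_ja .$$
So (1.3) and (1.4) give
$$\|u_2\|_A\le k^{-80}\|a\|^2,\qquad\|u_2\|_\infty+\|\nabla u_2\|_A\le k^{-80}\|a\|_A^2 .$$

This proves the assertion about $\Psi$ and $Z$. It also shows that the second term of $h$ contributes $O(k^{-50}\|a\|^2)$, because $\Lambda F$ changes only by $u$. The first term contributes $O(k^{-1}\|a\|^2)$ by (5.1).

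By (1.3), the first two derivatives of $\Psi'$ are at most $Ck^2$ in the norm $\|\cdot\|_A$. The corrections are therefore absorbed by (5.5), and $\tilde\Box\Psi'\le Ck\|a\|^2$.

For $\beta$, let $T\psi_j=\sqrt{\mu_j}\,e_j$ be the singular value decomposition. Perturbation theory for $T+z\alpha$ gives
$$\partial_z\partial_{\bar z}\beta=-\sum_j\frac{\chi(\mu_j)}{\mu_j}\Big(\|\alpha\psi_j\|^2-\sum_l|\langle\alpha\psi_j,e_l\rangle|^2\Big)-\sum_{j,l}\frac{\chi(\mu_j)-\chi(\mu_l)}{\mu_j-\mu_l}|\langle\alpha\psi_j,e_l\rangle|^2 .$$
The first part is non-positive by Bessel's inequality. In the second, one index belongs to the $O(1)$ eigenvalues below 2, so it is at most $C\|\alpha\|_4^2$. A complex gauge variation $u_2$ changes each $\log\mu_j$ by at most $C\|u_2\|_\infty$. Hence
$$\tilde\Box\beta\le C\|a\|_A^2\le C\lambda_0^{-2}\|a\|^2 .\qquad ∎$$

The next lemma is a second-order deformation lemma; compare [FG]. In it, $\Theta$ and $H$ are smooth functions of $h$, $\Psi$ and $Z$, with $0\le\Theta\le1$ and $H\ge h/5$.

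**Lemma 6.3.** *Let $0<\theta<1$. Suppose that whenever $H\le4$, $\Theta\ge\theta/2$ and $1\le\kappa\le1/\theta$, one has $\tilde\Box(\kappa\Theta+H)\le-k^{-2}\|a\|^2$ on a quaternionic space of dimension at least $C(q)$. Then a family with $H\le1$ is homotopic, through admissible connections, to one with $H\le4$ and $\Theta\le4\theta$.*

**Proof:** Put $\mathcal E=\kappa(\Theta-\theta)+H$. A quadratic form whose quaternionic average is negative definite is itself negative definite on a subspace of at least a quarter of the dimension. So at each point in question, $(\mathcal E\circ\mathrm{ex}_A)''\le-\delta\|\cdot\|^2_{L^4_1}$ on a large subspace, with $\delta>0$ uniform. Extend finitely many such subspaces to nearby $s$ by projection to $\ker\bar\partial_{A_s}$.

Take a very fine triangulation of $S^q$ with valence bounded in terms of $q$. At each vertex $p$ with $\Theta\ge2\theta/3$, choose in turn a unit vector $a_p$ in one of these subspaces. Choose it in $\ker d\mathcal E$, and orthogonal for the Hessian to the vectors already chosen at adjacent vertices. At the other vertices put $a_p=0$.

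Replace $A_s$ by $\mathrm{ex}_{A_s}(\eta\sum t_p(s)a_p)$, where the $t_p$ are barycentric coordinates and $\eta$ is small and uniform. This changes $\Theta$ by less than $\theta/10$. It lowers $\mathcal E$ by at least $c\delta\eta^2$ wherever $\Theta\ge0.8\,\theta$. Elsewhere it raises $\mathcal E$ by an amount which tends to zero with the mesh.

Increasing $\kappa$ raises $\mathcal E$ only where $\Theta>\theta$. So $\kappa$ can be taken from 1 to $1/\theta$ in finitely many steps, keeping $\mathcal E<3$. This gives $H\le4$ throughout and $\Theta\le4\theta$ at the end. ∎

*First deformation: bounding the Coulomb energy.* Take
$$H=h,\qquad\theta=\tfrac1{10},\qquad\Theta=1-(1+y)^{-1/6},\qquad y=(\Psi+1)/Mk^2,$$
where $M$ is a large constant. Let $\Gamma$ be the supremum of $\zeta(x)^8n(x,R)/(kR^3)$ over all balls with $R\ge\sigma$ and $n(x,R)\ge k^{1/200}$. For all $R\ge\sigma$,
$$n(x,R)\le k^{1/200}+Ck\,\big(\Gamma\zeta(x)^{-8}R^3\big)^{3/4}.$$
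Summing over dyadic $R$, and using $k^{1/200}\sigma^{-2.02}\le k$, gives
$$e\le Ck(1+\Gamma^{3/4}),\qquad\Psi\le Ck^2(1+\Gamma^{3/4}).$$

If $\Theta\ge\theta/2$ then $y\ge c$, so $\Gamma\ge c(My)^{4/3}$ is large. A ball which nearly attains $\Gamma$ has $R\le C\Gamma^{-1/3}\zeta(x_0)$ and $n(2B)\le16n(B)$. It is therefore a test ball, and (5.4) gives $\Box\Psi\le-ck\Gamma\|a\|^2$. Hence
$$\tilde\Box\Theta\le-cM^{1/3}k^{-1}\|a\|^2 .$$
For large $M$ this outweighs $\tilde\Box h$. Lemma 6.3 now yields a family with $h\le4$ and $\Psi+1\le30Mk^2$.

*Second deformation: raising the lowest eigenvalue.* Take
$$H=\tfrac15\big(h+(\Psi+1)/30Mk^2\big),\qquad\Theta=Z/N_0,\qquad\theta=1/(5N_0).$$
Suppose that $H\le4$. Since $\int\zeta^4\rho\ge k/4$, there is a test ball $B$ of fixed radius with $\zeta(x_0)\ge c$ and $n(B)\ge ck$. Write $\mathcal I(f)=\iint(d+\sigma)^{-2}f(x)f(y)$. The bound on $\Psi$ gives
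$$\mathcal I(|F|^21_{5B})\le Ck^2,\qquad n(x,R)\le CkR\quad(x\in2B,\ R\ge\sigma).\tag{6.4}$$
So $e\le Ck^{3/2}$ on $2B$. On a space $V$ of dimension at least $ck$, it follows that
$$\tilde\Box H\le-ck^{-2}\int(r+\sigma)^{-3.98}|a|^2+Ck^{-1/2}\|a\|^2 .\tag{6.5}$$
None of these constants depends on $\tau$.

Now let $\psi_j$ and $\mu_j$ be the eigensections and eigenvalues of $P$, and let $\dot P(a)$ be its first variation. Require that $\langle\dot P(a)\psi_j,\psi_l\rangle=0$ whenever $\mu_j\le\tau$ and $\mu_l\le k^{2/5}$. By CLR these are $O(k^{4/5})$ conditions. Then
$$Z''(a)=\sum_j|f'(\mu_j)|\Big(-\|[a,\psi_j]\|^2+\sum_{\mu_l>k^{2/5}}\frac{|\langle\dot P(a)\psi_j,\psi_l\rangle|^2}{\mu_l-\mu_j}\Big).\tag{6.6}$$

Let $\xi_0,\dots,\xi_3$ lie in the spectrum above $k^{2/5}$, and let $\chi$ be a cutoff equal to 1 on $2B$ and supported in $5B$. Up to a negligible term in $Da$,
$$\textstyle\sum_i\langle\dot P(I_ia)\psi,\xi_i\rangle=2\big\langle[a,\psi],\sum_iI_i^{-1}d_A(\chi\xi_i)\big\rangle .$$
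The last sum is $D^*(\chi\xi)$. By the Weitzenböck formula its squared norm is at most $(1+Ck^{-2/5})\sum\langle P\xi_i,\xi_i\rangle$. By duality, the two parts of (6.6) nearly cancel in the quaternionic sum:
$$\Box Z\le C_\tau k^{-2/5}\|a\|^2.\tag{6.7}$$

Diagonalise the form $\int(r+\sigma)^{-3.98}|a|^2$ on $V$. If half of its eigenvalues exceed $k^{1.7}$, then (6.5) and (6.7) verify the hypothesis of Lemma 6.3. Otherwise replace $V$ by the lower half. It will be shown that $\Box Z\le-c_\tau\|a\|^2$ on a large subspace, which again suffices by (6.5). There are three steps.

(i) *The positive part of (6.6) is small.* The forms in $V$ now have only $o(1)$ of their mass where $r\le k^{-0.45}$. Cut that set off and use (1.6). This gives $\|a-Sa\|=o(\|a\|)$, where $S=\exp(-\sigma^2\nabla^*\nabla)$.

Let $\psi$ be an eigensection with eigenvalue at most $\tau$. By (1.7) the map $a\mapsto a\otimes\nabla\psi$ is bounded from $L^2$ to the norm $\|\cdot\|_{-A}$. By domination of kernels, its composition with $S$ has squared Hilbert–Schmidt norm at most $C\sigma^{-2}\|\nabla\psi\|^2\le Ck^{0.98}$. So after $o(k)$ further conditions,
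$$\|a\otimes\nabla\psi\|_{-A}=o(\|a\|)$$
for all such $\psi$. The positive part of (6.6) is then $o(\|a\|^2)$.

(ii) *The bracket is comparable to the product.* Take $\psi$ in one of the two summands on which $P$ acts. The scalar 1-form $\alpha=\langle a,\psi\rangle$ has compact support in $2B$, so $\|\alpha\|\le C\|D\alpha\|_{H^{-1}}=o(\|a\|)$ by (i). For $\mathfrak{su}(2)$ one has $|[a,\psi]|^2+|\alpha|^2\ge c|a|^2|\psi|^2$.

Since $\Theta\ge\theta/2$, some eigenvalue has $|f'(\mu_j)|\ge c$. For its eigensection $\psi$,
$$\Box Z\le-c\int|\psi|^2|a|^2+o(\|a\|^2).\tag{6.8}$$

(iii) *The forms cannot all lie where $\psi$ is small.* Put $\delta=\sqrt\tau$, so that $\|\bar\partial\psi\|\le\delta$, and put $\varphi=\log(|\psi|^2+\delta)$. The Bochner formula gives
$$i\Lambda\partial\bar\partial\varphi\ge-C-C\delta^{-1}|\bar\partial\psi|\,(|\psi|+|\nabla\psi|).$$
The left side has integral zero, so it is bounded in $L^1$. By (1.7), $|\varphi|\le C$ on a set of definite measure. Hence $\|\varphi\|_1\le C$.

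Let $\eta$ be the function of $\varphi$ which is 1 for $\varphi\le\frac12\log\delta$, is 0 for $\varphi\ge\frac14\log\delta$, and is linear in between. Integration by parts gives $\|\eta\|^2_{H^1}\le C/|\log\delta|$.

Let $b=\sum|a_i|^2$, summed over an orthonormal basis of $V$. By CLR, $D^*D$ has at most $C(n(x,2R)+L^2)$ Dirichlet eigenvalues below $LR^{-2}$ on $B(x,2R)$. Apply this to cutoffs of the $a_i$, with $L$ a large constant. The result is
$$\int_{B(x,R)}b\le C(1+n(x,2R))+\tfrac1{100}\int_{B(x,2R)}b .$$
Multiply by $R^{-2}b(x)$, sum over dyadic $R\ge\sigma$, and integrate in $x$. The kernel of $\mathcal I$ is comparable to that of $\|S_0(\cdot)\|^2_{H^{-1}}$, where $S_0=e^{\sigma^2\Delta}$. So the Cauchy–Schwarz inequality and (6.4) give
$$\mathcal I(b)\le Ck^2+Ck\,\mathcal I(b)^{1/2},$$
that is, $\mathcal I(b)\le Ck^2$. Therefore
$$\sum_i\int\eta|a_i|^2\le o(k)+\int\eta\,S_0b\le o(k)+Ck\,|\log\delta|^{-1/2}.$$

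Fix $\tau$ so small that this is less than $\frac14\dim V$. On a quaternionic subspace of half the dimension one then has $\int\eta|a|^2\le\frac12\|a\|^2$, and hence $\int|\psi|^2|a|^2\ge\frac12\delta\|a\|^2$. With (6.8), this verifies the hypothesis of Lemma 6.3.

*End of the proof.* The resulting family has $Z<1$, so $\mu\ge\tau/2$. It also has $\|F^+\|_4\le Ck^{-5}$, so it lies in $\mathcal R_k$. Apply the flow of Lemma 1.8. The flow preserves integrability and moves the connections by $O(k^{-5})$ in $L^2$. So the bounds on $\mu$, $\Psi$ and $\int\zeta^4\rho$ persist with slightly worse constants, and (6.4) supplies the ball $B$.

The whole homotopy consists of unobstructed integrable connections, and it is stable at both ends. Since $\Lambda F$ is small, all line subsheaves along it have degree at most 1. By Lemma 2.1 and general position it can be moved into $\mathcal S_k^u$, keeping its ends fixed. This proves Proposition 6.1. ∎

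## 7. Splitting off instantons.

Recall the grafting construction [DK, Ch. 7]. Given a frame of $E$ at $x$, use normal coordinates $z$ and the radial gauge of $A$. Let $\mathsf I_\lambda$ be the one-instanton of scale $\lambda$ in singular gauge, and $\chi$ a cutoff equal to 1 near 0. For $\lambda\ll\ell$ the *graft*
$$A^\#=(1-\chi(|z|/\lambda))\,A+\chi(|z|/\ell)\,\mathsf I_\lambda$$
is a connection of charge $k+1$. On $B(x,\ell)$,
$$F^+(A^\#)=F^+(A)+\lambda^2\ell^{-4}\Phi(z/\ell)+O_A\big(\lambda^2/(\lambda^2+|z|^2)+\lambda^4\ell^{-6}\big).\tag{7.1}$$
Here $\Phi$ is a fixed bounded form. Its integral is a non-zero multiple of the isometry in $\Lambda^+\otimes\mathfrak{su}(2)$ determined by the frame.

Radial gauges with a given value at $x$ lie in a contractible set. So grafting with a fixed frame defines a map $T_x$ from compact subsets of $\mathcal A_k$ to $\mathcal A_{k+1}$, which is canonical up to homotopy.

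The function $\mu$ is *lower semicontinuous under grafting*, in the following sense. Suppose that grafts $A_i^\#$ of $A$, at any number of points, converge to $A$ in $L^1$ and stay bounded in $L^2$. Then $\liminf\mu(A_i^\#)\ge\mu(A)$. Indeed, the lowest eigensections are bounded by (1.7), so they are bounded in $L^2_1$ for $A$, and one can pass to a weak limit.

In particular, for small $\lambda$, the map $T_x$ takes any compact subset of $\mathcal R_k$ into $\mathcal R_{k+1}$. Up to homotopy it does not depend on the point, the frame or the scales. Scales will be shrunk without comment whenever a new compact family appears.

**Lemma 7.2.** *Let $\varepsilon>0$ and let $k$ be large. Let $A$ be ASD, and suppose that $B(x,k^{-1/10})$ is Euclidean and $n(x,k^{-1/5})\ge1$. Then a path with $\|F^+\|_\sharp\le\varepsilon$, constant outside this ball, joins $A$ to a graft of arbitrarily small scale at a point of the ball.*

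**Proof:** Take $x$ as origin. The first aim is to produce a *neck*: a dyadic shell of energy $o(1)$ which encloses energy at least $3/4$. If $r$ ever falls below a suitable $r_0(k)$ at a point well inside the ball, such a shell exists by the pigeonhole principle. So suppose that this does not happen.

Put $T=\frac1{10}\log k$. Let $\Omega$ be an annulus contained in $\{k^{-1/5}<|z|<\frac12k^{-1/10}\}$, with $n(\Omega)\le n$ and $n\ge T^{1/2}$. Consider
$$\mathcal E=n^{40}\int|z|^4|F^+|^4+\int_\Omega\log(k^{-1/10}/|z|)\,\rho$$
under variations supported in $\Omega$. Suppose that the first term is initially at most 1. As long as $\mathcal E$ stays below its initial value plus 1, one has $\int|z|^4|F^+|^4\le Cn^{-37}$. It follows that $\|F^+\|_\sharp=o(1)$ and $n(\Omega)\le n+1$.

If $n(\Omega')>n^{9/10}$, Lemma 4.1 provides a form $a\ne0$. By (1.5) and (5.1) it satisfies $\Box\mathcal E\le-\|a/|z|\,\|^2$. A step along one of the directions $\pm I_ja$ then lowers $\mathcal E$. It does so by a definite amount, because $r\ge r_0$ bounds the connections in $L^4_1$ modulo gauge. Since $\mathcal E$ is bounded below, finitely many steps achieve $n(\Omega')\le n^{9/10}$.

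Start with the whole annulus and $n=k$, and repeat with $\Omega'$ and $n^{9/10}$. After $O(\log\log k)$ rounds, an annulus of logarithmic length at least $T/2$ has energy at most $T^{1/2}$. It contains a neck.

In an Uhlenbeck gauge on the neck, cut the connection off so that it is trivial on a shell. This costs $o(1)$ in $\|F^+\|_\sharp$. The inner part is now a connection on $S^4$, of positive charge and with small $\|F^+\|_\sharp$, so it flows to an instanton. So does a small graft onto an instanton of charge one less. The moduli spaces on $S^4$ are connected [T2], so these two connections are joined by a path with $\|F^+\|_\sharp$ small.

Cut this compact path off very near $\infty$ and shrink it into the neck. The flat $\sharp$-norm is scale invariant and is bounded by a multiple of the round one, so the path is as required. ∎

**Proposition 7.3.** *Suppose that $\mathcal R_l$ is $(q-1)$-connected for all large $l$. Then for large $k$ every map $S^q\to\mathcal R_k$ is homotopic to a product of maps $T_x\circ g$, with $g:S^q\to\mathcal R_{k-1}$. For $q=0$ this means that every component contains a graft.*

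**Proof:** Apply Proposition 6.1. The properties of $B$ give, for each $s$, any fixed number of widely separated balls to which Lemma 7.2 applies. Each of the resulting paths can also be used for nearby $s$, after first making the connection independent of $s$ on the ball.

Changing a connection on $q+1$ such balls lowers $\mu$ by at most $Ck^{-1/5}$, as one sees by cutting off an eigensection and using (1.7). So if $\varepsilon$ is small in terms of $\tau$, any $q+1$ disjoint moves can be made simultaneously within $\mathcal R_k$.

Take the barycentric subdivision of a fine triangulation of bounded valence, and colour its vertices $0,\dots,q$ in the usual way. Fix distinct points $x_0,\dots,x_q$. Assign to each vertex one of the moves available on its star. Do this so that the balls avoid the $x_i$ and adjacent vertices receive disjoint balls.

Continue the move at a vertex of colour $i$ by carrying the small instanton along a path to $x_i$, and there bringing it to a fixed frame and gauge. The paths are chosen to avoid the balls and paths of adjacent vertices. Perform each move completely on the dual cell of its vertex, tapering it off within the star.

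On a dual cell whose set of colours is $J$, the map now has the form $T_J\circ g_J$. Here $T_J$ grafts at the points $x_i$ for $i\in J$, and $g_J$ takes values in $\mathcal R_{k-|J|}$.

Choose a base point in the image of $T_{\{0,\dots,q\}}$. The spaces $\mathcal R_{k-|J|}$ are $(q-1)$-connected. So the $(q-1)$-skeleton of the dual complex can be contracted to the base point cell by cell, each cell keeping its form. Extend the homotopy over the $q$-cells in the same way. Each $q$-cell then defines a sphere in the image of some $T_{x_i}$. ∎

## 8. Contracting the spheres.

**Proposition 8.1.** *For each large $k_1$ there is a number $j$ such that every map $g:S^q\to\mathcal R_{k_1}$ becomes null-homotopic after grafting $j$ instantons.*

**Proof:** Constants may now depend on $k_1$. The point is that $j$ does not depend on $g$. By Proposition 6.1, $g$ can be taken to be ASD with $\mu\ge\tau/4$.

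*Step 1: moving $g$ into a fixed set which is compact modulo gauge.* Let $\Psi_0$ be $\Psi'$ with $\lambda_0=0$. Consider an ASD connection with $\mu\ge\tau/8$ and $\Psi_0$ large. The minimum $r_*$ of $r$ is at most $e^{-c\Psi_0}$. Around a point where it is attained, between the radii $r_*$ and $r_*^{1/2}$, there is an annulus whose modulus tends to infinity and whose energy tends to zero as $\Psi_0\to\infty$.

Let $v$ be the dilation field, cut off at the middle radius of this annulus, and let $a=\pm\iota_vF$. The variation $a$ transports $\rho$ along $v$, so $d\Psi_0(a)\le-c$ for one choice of sign. Also
$$\|d_A^+a\|+\|d_A^+a\|_\sharp=o(1),\qquad\|a\|+\|d_A^+a\|_{4/3}\le Cr_*^{1/2}.$$
By (1.4), $a$ can be corrected to a tangent vector to the moduli space with $d\Psi_0(a)\le-c$ and $\|a\|\le Ce^{-c\Psi_0}$.

Patch these vectors together and follow the resulting flow down to a large level $\Psi_0=L$. The total change in $\mu$ is at most $Ce^{-cL}$. So $g$ moves into the set $\{\Psi_0\le L,\ \mu\ge\tau/8\}$, which is compact modulo gauge by [U].

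*Step 2: a uniform filling.* This compact set lies in a finite complex $Y$ which maps to $\mathcal B^*_{k_1}$. The homotopy groups of $\mathcal B^*_{k_1}$ are finitely generated and its fundamental group is polycyclic, so it has the homotopy type of a complex with finite skeleta. Attach finitely many cells to $Y$ to make the map $(q+1)$-connected.

The pull-back of the space of irreducible connections to the enlarged complex is $q$-connected. So $g$ extends to a disc in a fixed subset of $\mathcal A_{k_1}$ which is compact modulo gauge. The metric parameter extends over the disc by convexity. Take the extension to be radially constant on a collar of the boundary.

*Step 3: grafting.* A *generation* consists of grafts on disjoint balls of radius $\ell$, arranged in $C\ell$-dense groups of bounded size. The scales are given by $\lambda_i^2=\alpha_i\ell^4$, with the $\alpha_i$ bounded.

In each group the frames are obtained by parallel transport from one fixed frame. They are then rotated so that the vectors $m_i=\int\Phi$ positively span $\Lambda^+\otimes\mathfrak{su}(2)$. This is possible because $SO(3)$ spans the $3\times3$ matrices and has mean zero. The frames are defined on the whole disc, so they are homotopic to constant ones.

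As $\ell\to0$ the change of connection tends to zero in $L^1$ and is bounded in $L^2$. So $\mu$ falls by at most $o(1)$, uniformly on sets which are compact modulo gauge.

For the first generation take $\alpha_i$ equal to a large constant $\alpha$ off the collar, decreasing to $\ell$ at the boundary. The one-instanton has no parallel adjoint sections, so a section satisfies $\int|\nabla\psi|^2\ge c\lambda_i^{-2}\int|\psi|^2$ on each core. The Hardy and Poincaré inequalities for $|\psi|$ then give $P\ge c\alpha-C$ off the collar. Thus $\mu\ge\tau/10$ on the whole disc, while $\|F^+\|_4=o(1)$ on its boundary.

For each later generation take $\alpha_i=\eta\,\langle-F^+(x_i),m_i\rangle_++\ell$, where $\eta$ is a small constant and the new $\ell$ is much smaller than all earlier scales. By (7.1),
$$\|F^+_{\rm new}\|_4^4\le(1-c\eta+C\eta^2)\|F^+\|_4^4+o(1),$$
where $c$ and $C$ do not depend on the generation.

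After finitely many generations the disc lies in $\mathcal R_{k_1+j}$. At every stage the connections range over a fixed set which is compact modulo gauge, so $j$ is independent of $g$.

On the boundary $F^+$ is small throughout. It remains small, and $\mu$ remains bounded below, when the generations are shrunk in reverse order. So the boundary is homotopic in $\mathcal R_{k_1+j}$ to $g$ with $j$ small instantons grafted on. ∎

**Proof of Theorem 1.1:** Step 3, applied to a single connection, shows that some $\mathcal R_k$ is non-empty. Grafting then shows that all later ones are.

Suppose inductively that $\mathcal R_k$ is $(q-1)$-connected for all large $k$. Choose $k_1$ so that Proposition 7.3 applies for all $k>k_1$ and Proposition 8.1 applies at $k_1$. By repeated use of Proposition 7.3, every $q$-sphere in $\mathcal R_k$ is a product of spheres obtained from $\mathcal R_{k_1}$ by grafting $k-k_1$ instantons. These are null-homotopic once $k\ge k_1+j$.

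Hence $\mathcal R_k$, and with it $\mathcal S_k^u$, is $Q$-connected for all large $k$. By §2, this proves the theorem and Corollary 1.2. ∎
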